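\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boI}{\mathcal{I}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\gE}{\mathfrak{e}}
\newcommand{\gs}{\mathfrak{s}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{step}{Step}
\newtheorem{thm}{Theorem}

\begin{document}

\title{Soliton resolution in the energy space for the Landau-Lifshitz equation of one-dimensional biaxial ferromagnets}
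\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the one-dimensional Landau-Lifshitz equation with a biaxial anisotropy. Every weak solution with finite energy splits, as time tends to infinity, into domain walls, breathers and their bound states. The remainder tends to zero in the uniformly local $H^1$-norm. No smallness, no additional regularity or decay, and no spectral genericity are required. The solitons and the asymptotic distribution of the energy among the speeds are read from the spectral data of the initial condition.

The proof replaces the steepest descent method by a maximum principle on the elliptic spectral curve. It also shows that finite-energy weak solutions are unique and conserve the energy, so that the equation is globally well-posed in the energy space.
\end{abstract}

\section{Introduction}

The magnetization $m : \R \times \R \to \S^2$ of an undamped one-dimensional ferromagnet obeys the Landau-Lifshitz equation
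\begin{equation}
\tag{LL}\label{LL}
\partial_t m + m \times \big( \partial_{xx} m - J m \big) = 0, \qquad J := \diag(\lambda_1, 0, \lambda_3).
\end{equation}
We assume throughout that the material is biaxial, that is $0 < \lambda_1 < \lambda_3$. The Hamiltonian is
$$E(m) := \int_\R e(m), \qquad e(m) := \frac{1}{2} \big( |\partial_x m|^2 + \lambda_1 m_1^2 + \lambda_3 m_3^2 \big).$$

Three kinds of elementary motions are known. Small perturbations of the ground states $\pm e_2$ propagate as spin waves, with dispersion relation $\omega^2 = (k^2 + \lambda_1)(k^2 + \lambda_3)$. The non-constant travelling waves are the domain walls, which connect the two ground states. Up to translations and half-turns around the three axes, they are labelled by their speed $c$ and their energy $2 \mu > 0$, subject to
\begin{equation}
\label{walls}
(\mu^2 - \lambda_1)(\lambda_3 - \mu^2) = c^2 \mu^2
\end{equation}
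(see~\cite[Appendix C]{dLG2}). Finally, there are breathers, which are periodic in time in a moving frame (see e.g.~\cite{Bob}).

De Laire and Gravejat~\cite{dLG2} proved the local well-posedness of~\eqref{LL} for smooth data, and justified on bounded time intervals its approximation by the Sine-Gordon equation when $\lambda_1 \ll 1 \ll \lambda_3$. They left open the Cauchy problem at the level of the energy. Our goal is to describe the dynamics at this level, for all times and all biaxial anisotropies. We show that the motions above are the only ingredients of the long-time behaviour, as predicted by the soliton resolution conjecture.

\subsection{Main results}

The energy set $\boE$ consists of the maps $m : \R \to \S^2$ with $E(m) < \infty$. As in~\cite{dLG2}, its distance is given by the norm $\| m_1 \|_{H^1} + \| m_2 \|_{L^\infty} + \| m_2' \|_{L^2} + \| m_3 \|_{H^1}$. A map in $\boE$ has limits $s^\pm e_2$ at $\pm \infty$, with $s^\pm \in \{ - 1, 1 \}$. We also set
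$$\| f \|_{H_{\rm ul}^1} := \sup_{x \in \R} \| f \|_{H^1(x, x + 1)}.$$
A \emph{weak solution} is an $\S^2$-valued map, whose energy is locally bounded in time, and which satisfies $\partial_t m + \partial_x (m \times \partial_x m) = m \times J m$ in the sense of distributions. Since $\partial_t m \in L_{\rm loc}^\infty(H^{- 1})$, it is H\"older continuous in time with values in $L^\infty$. In particular, the signs $s^\pm$ do not depend on time.

In order to name the solitons, we use the spectral problem of Sklyanin~\cite{Skl} (see also~\cite{FT}). Let $\sn$, $\cn$ and $\dn$ be the Jacobi functions with modulus $(1 - \lambda_1/\lambda_3)^{1/2}$ and quarter periods $K$ and $K'$. Set
$$w_1 := i \sqrt{\lambda_3 - \lambda_1} \, \cn(u), \quad w_2 := i \sqrt{\lambda_3} \, \dn(u), \quad w_3 := \sqrt{\lambda_3 - \lambda_1} \, \sn(u), \quad k := w_2, \quad \omega := w_1 w_3.$$
The matrix $W := \diag(w_1, w_2, w_3)$ satisfies $W^2 = k^2 + J$, and its poles form the set $\boP := i K' + 2 K \Z + 2 i K' \Z$. The function $k$ maps the strip $\Sigma := \{ |\Im u| < K' \}$ onto the upper half-plane, with fibres $\pm u + 2 K \Z$. On $\partial \Sigma \setminus \boP$, the matrix $W$ is real, and $k$ is a local coordinate, which runs once through $\R$ on each period of each boundary line. We define the \emph{speed}
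$$v(u) := - \frac{\Im \omega(u)}{\Im k(u)}.$$
It is invariant under $u \mapsto u + 2 K$ and $u \mapsto \bar{u}$, and it extends continuously to $\partial \Sigma \setminus \boP$ as the group velocity $- d\omega/dk$. Since $|\omega|$ is a strictly convex and superlinear function of $k \in \R$, each real number is the speed of exactly one boundary point, up to these two symmetries.

We next introduce the matrices
$$\tau_1 := \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \quad \tau_2 := \begin{pmatrix} 1 & 0 \\ 0 & - 1 \end{pmatrix}, \quad \tau_3 := \begin{pmatrix} 0 & i \\ - i & 0 \end{pmatrix}, \qquad \gs(b) := - \frac{i}{2} \, b \cdot \tau \quad (b \in \C^3),$$
and the column vectors $\epsilon_1 := (1, 0)^T$ and $\epsilon_{- 1} := (0, 1)^T$. Given $m \in \boE$ and $u \in \Sigma$, the Jost matrix $M = (\psi^-, \psi^+)$ is the solution to
\begin{equation}
\label{ode}
\partial_x M = \gs(W m) M + \frac{i k}{2} M \tau_2,
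\end{equation}
whose columns satisfy $\psi^-(- \infty) = \epsilon_{s^-}$ and $\psi^+(+ \infty) = \epsilon_{- s^+}$. We check below that $a := \det M$ is a non-zero holomorphic function on $\Sigma$ with $|a| \leq 1$, and that it is conserved along the flow. Its zeros are the \emph{eigenvalues} of $m$. They are symmetric under conjugation, and we count them with multiplicity, modulo $2 K$. The continuous spectrum is described by the boundary measure $\nu$ of $a$, which is the weak limit of $- \log |a| \, dk$ on the curves $\{ \Im k = \varepsilon \}$ as $\varepsilon \to 0$. We gather them into the measure
\begin{equation}
\label{def:e}
\gE := \sum_{a(u) = 0} 2 \Im k(u) \, \delta_u + \frac{\nu}{\pi} \quad {\rm on} \ \overline{\Sigma}/2 K \Z.
\end{equation}
A \emph{soliton with speed $c$} is a weak solution for which $a$ is a non-constant Blaschke product, all of whose zeros have speed $c$.

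\begin{thm}
\label{thm:res}
Let $m$ be a weak solution to~\eqref{LL} on $\R \times [0, \infty)$. Let $(c_j)$ be the list, possibly empty or infinite, of the distinct speeds of the eigenvalues of $m(\cdot, 0)$. For each $j$, there exist a function $\beta_j : \R_+ \to [0, 1]$, and solitons $(Q_{j, \beta})_{0 \leq \beta \leq 1}$, whose eigenvalues are exactly those of $m$ with speed $c_j$, and whose energy $E_j$ and limits $s_j^\pm e_2$ do not depend on $\beta$, such that the following statements hold.

$(i)$ Assume that $c_1, \ldots, c_N$ include the speeds of the finitely many real eigenvalues. Then
\begin{equation}
\label{resolution}
\limsup_{t \to \infty} \Big\| m(\cdot, t) - s^- e_2 - \sum_{j = 1}^N \big( Q_{j, \beta_j(t)}(\cdot, t) - s_j^- e_2 \big) \Big\|_{H_{\rm ul}^1}^2 \leq C \sup_{j > N} E_j,
\end{equation}
where $C$ only depends on $\lambda_1$. The right-hand side tends to $0$ as $N \to \infty$, and it vanishes when there are only $N$ speeds.

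$(ii)$ The soliton $Q_{j, \beta}$ does not depend on $\beta$, unless $\nu$ has an atom at the point with speed $c_j$.

$(iii)$ We have $E(m) = \sum_j E_j + \nu(\partial \Sigma/2 K \Z)/\pi$. Moreover, when $\gE(\{ v = c \}) = 0$,
$$\int_{- \infty}^{c t} e(m)(x, t) \, dx \to \gE \big( \{ v < c \} \big) \quad {\rm as} \ t \to \infty.$$
\end{thm}

The solitons in Theorem~\ref{thm:res} are constructed in Proposition~\ref{prop:sol}, and their positions and phases are given by formula~\eqref{shift}. They depend on $(x, t)$ only through the values at their eigenvalues of $e^{i \theta}$, where
$$\theta := k x + \omega t,$$
and of its $u$-derivatives when an eigenvalue is multiple. For one simple real eigenvalue, we have $k = i \mu$ and $e^{i \theta} = e^{- \mu (x - c t)}$, so that the soliton is a domain wall. The two branches of~\eqref{walls} are then parametrized by the circle $\R/2 K \Z$. For one simple pair $(u, \bar{u})$, the soliton is a function of $x - c t$ and of one rotating phase, that is a breather. Several eigenvalues with the same speed give a bound state of these objects. When there are no eigenvalues, the solution converges uniformly to a ground state.

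The inverse scattering transform for~\eqref{LL} goes back to~\cite{Skl, Mik}. Long-time asymptotics were derived by Bikbaev and Its~\cite{BI}, and proved by Desiraju, Its and Prokhorov~\cite{DIP}, for smooth and rapidly decaying data without solitons. For other integrable equations, the steepest descent method gives soliton resolution for generic data in weighted spaces (see e.g.~\cite{BJM, CLL}). The other results on solitons of the Landau-Lifshitz equation that we know of are perturbative. We refer to~\cite{dLG1, Bah} for orbital and asymptotic stability in the easy-plane case, and to~\cite{IMS, LWZ} for recent works on the asymptotic stability of a single domain wall.

In the energy space, the function $a$ need not be continuous up to $\partial \Sigma$. We can exclude neither multiple or accumulating zeros, nor a singular part in $\nu$. An atom of $\nu$ is the analogue of the rogue waves of infinite order in~\cite{BLM}. We prove that the corresponding wave disperses. If it has exactly the speed of a soliton, then $\beta_j(t)$ stands for the fraction of this wave which lies behind the soliton, and we do not determine whether this fraction converges. Nor do we compute the leading term of the radiation, beyond its energy in $(iii)$.

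Theorem~\ref{thm:res} does not rely on a Cauchy theory, but its proof provides one.

\begin{thm}
\label{thm:cauchy}
Given $m^0 \in \boE$, there exists a global weak solution to~\eqref{LL} with initial datum $m^0$, and any weak solution with this datum coincides with it. Its energy is constant, and the flow map is continuous from $\boE$ to $C^0([- T, T], \boE)$ for any $T > 0$.
\end{thm}

This answers the question in~\cite{dLG2} for one-dimensional biaxial ferromagnets. Only existence was known~\cite{SSB, dL}. We refer to~\cite{JS} for a discussion of uniqueness and energy conservation in the isotropic case. As a consequence of the two theorems, we can describe the perturbations of the walls on both branches.

\begin{cor}
\label{cor:wall}
Let $m_*$ be a domain wall and $\varepsilon > 0$. If $m^0$ is close enough to $m_*$ in $\boE$, then it has exactly one real eigenvalue, and the rest of the measure $\gE$ has mass less than $\varepsilon$. If no other eigenvalue shares the speed $c$ of the real one, then $m(\cdot + c t, t)$ converges in $H_{\rm loc}^1$ to a domain wall as $t \to \infty$.
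\end{cor}

\subsection{The spectral data of a weak solution}

Our starting point is that the Lax pair still governs weak solutions. We write $z = (x, t)$.

\begin{prop}
\label{prop:jost}
$(i)$ For $m \in \boE$, the Jost matrix exists and is unique. It is holomorphic in $u \in \Sigma$ and continuous in $m$. Its columns satisfy $|\psi^\pm| \leq 1$, and
\begin{equation}
\label{sym}
M(\bar{u}) = \overline{M(u)}, \qquad M(u + 2 K) = \tau_2 M(u) \diag(s^-, - s^+).
\end{equation}

$(ii)$ For a weak solution $m$, there exist matrices $T(z', z) \in SL_2(\C)$, holomorphic in $u \in \C \setminus \boP$ and unitary on $\partial \Sigma \setminus \boP$, such that
\begin{equation}
\label{evol}
M(z') \, e^{- i (\theta(z') - \theta(z)) \tau_2/2} = T(z', z) M(z).
\end{equation}
When $t' = t$, we have $\| T(z', z) \| \leq e^{|x' - x| \Im k/2}$ on $\Sigma$. By~\eqref{evol}, the function $a$ is conserved.
\end{prop}

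We say that a function $f$ on $\Sigma$ is \emph{symmetric} when $f(\bar{u}) = \overline{f(u)}$ and $f(u + 2 K) = \pm f(u)$. The sign is given by the parity of the number of its real zeros in a period. By~\eqref{sym}, $a$ is symmetric with sign $s^- s^+$. For $\kappa > \sqrt{\lambda_3}$, we denote by $u_\kappa$ the point of the segment $i (0, K')$ at which $k = i \kappa$.

\begin{prop}
\label{prop:trace}
Let $m \in \boE$, and let $\boI$ be the set of all maps in $\boE$ with the same function $|a|$ as $m$.

$(i)$ We have $E(m) = \lim_{\kappa \to \infty} - 2 \kappa \log |a(u_\kappa)|$, and this number is the total mass of $\gE$. The boundary measure of $a$ does not charge $\boP$.

$(ii)$ The set $\boI$ is relatively compact in $H_{\rm loc}^1$. Moreover, $- 2 \kappa \log |\psi^-(x, u_\kappa)|$ converges to the energy on $(- \infty, x)$ as $\kappa \to \infty$, uniformly with respect to $x \in \R$ and to the map in $\boI$.
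\end{prop}

Deducing compactness from the values of $a$ at large imaginary $k$ is in the spirit of~\cite{KVZ, KT}.

\subsection{Sketch of the proof of Theorem~\ref{thm:res}}

We identify all the limits of $m(x_n + \cdot, t_n)$ as $t_n \to \infty$. They turn out to be reflectionless, as are the right limits of Jacobi matrices in the theorem of Remling~\cite{Rem}. As in nonlinear Fourier analysis~\cite{TT}, we treat the Jost solutions as bounded holomorphic functions, so that they form a normal family.

Fix two signs $s^\pm$, and a symmetric Blaschke product $B$ on $\Sigma$ with sign $s^- s^+$. We write $f \equiv g$ when $f - g$ vanishes at each zero of $B$, at least to the same order as $B$. A \emph{jet} is a class for this relation of functions holomorphic near these zeros. A \emph{$B$-frame} of a map $q \in C^0(\R, \S^2)$ is a matrix $\Phi(x, u) = (\phi^-, \phi^+)$, holomorphic in $u \in \Sigma$, which satisfies~\eqref{ode} with $m = q$, the symmetries~\eqref{sym}, and
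$$|\phi^\pm| \leq 1, \qquad \det \Phi = B.$$
By the Hadamard inequality, its boundary values are unitary almost everywhere. Frames are rigid in the following sense, where $\adj$ stands for the adjugate matrix.

\begin{lem}
\label{lem:rigid}
Let $\Phi$ and $\tilde{\Phi}$ be $B$-frames of $q$ and $\tilde{q}$, with the same signs. If $\Phi \adj \tilde{\Phi} \equiv 0$, then $q = \tilde{q}$. If $\phi^\mp \equiv 0$, then $q$ is the constant $s^\pm e_2$.
\end{lem}

Solitons are obtained by prescribing the ratio of the two columns of a frame.

\begin{prop}
\label{prop:sol}
Assume that $k$ is bounded on the zeros of $B$. Let $\gamma$ be an invertible jet, with $\gamma(\bar{u}) \equiv \overline{\gamma(u)}$ and $\gamma(u + 2 K) \equiv - s^- s^+ \gamma(u)$. There exists a global weak solution $Q$, with limits $s^\pm e_2$ and with $a = \pm B$, such that each map $Q(\cdot, t)$ has a $B$-frame satisfying
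\begin{equation}
\label{jet}
\phi^+ \equiv \gamma e^{- i \theta} \phi^-.
\end{equation}
The value $Q(x, t)$ depends on $(x, t)$ only through the jet of $e^{i \theta}$.
\end{prop}

We now consider a weak solution $m$ and a speed $c \in [- \infty, \infty]$. We split the zeros and the boundary measure of $a$ according to their speeds, so as to write
$$a = a_{< c} \, B_c \, S_c \, a_{> c}.$$
Here, $a_{< c}$ and $a_{> c}$ correspond to $\{ v < c \}$ and $\{ v > c \}$. The Blaschke product $B_c$ gathers the zeros with speed $c$, and the singular inner function $S_c$ corresponds to the possible atoms with speed $c$. The four factors are bounded by $1$. Their moduli are invariant under the two symmetries, so that we can choose them symmetric, with $S_c > 0$ on $\R$. Let $s_c^-$ be the product of $s^-$ by the sign of $a_{< c}$, and $s_c^+$ the product of $s^+$ by the sign of $a_{> c}$. Then $B_c$ has sign $s_c^- s_c^+$. We finally set
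$$\Delta_\beta := \diag \big( a_{< c} \, S_c^\beta, \, a_{> c} \, S_c^{1 - \beta} \big).$$

Let $t_n \to \infty$ and $x_n/t_n \to c$. By Propositions~\ref{prop:jost} and~\ref{prop:trace}, the Montel theorem and~\eqref{ode}, we have, up to a subsequence,
\begin{equation}
\label{conv}
m(x_n + \cdot, t_n) \to m_\infty \ {\rm in} \ H_{\rm loc}^1, \qquad M(x_n + \cdot, t_n) \to M_\infty \ \text{locally uniformly on } \R \times \Sigma.
\end{equation}
The next result is the heart of the proof.

\begin{prop}
\label{prop:lim}
Assume~\eqref{conv}. There exists $\beta \in [0, 1]$ such that $M_\infty \Delta_\beta^{- 1}$ is a $B_c$-frame of $m_\infty$, with signs $s_c^\pm$. If a second sequence $(x_n', t_n)$ converges in the sense of~\eqref{conv}, and if $x_n' - x_n = O(\log t_n)$, then the same number $\beta$ is suitable for both sequences.
\end{prop}

These results are enough to establish the main theorem.

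\begin{proof}[Proof of Theorem~\ref{thm:res}]
Fix $c = c_j$, and take jets with respect to $B_c$. On the zeros of $B_c$, we have $\Im k \leq E(m)/2$. Since $|v| = 2 |\Re k| + o(1)$ when $|k| \to \infty$ with $\Im k$ bounded, the function $k$ is bounded on these zeros. The vectors $\psi^\pm$ do not vanish and $a \equiv 0$, so that $\psi^+ \equiv \gamma \psi^-$ at $z = 0$, for a unique invertible jet $\gamma$. By~\eqref{evol}, we have $\psi^+ \equiv \gamma e^{- i \theta} \psi^-$ at any $z$. Hence, the columns of $M \Delta_\beta^{- 1}$ satisfy~\eqref{jet} for the jet
\begin{equation}
\label{shift}
\gamma_\beta := \gamma \, \frac{a_{< c}}{a_{> c}} \, S_c^{2 \beta - 1}.
\end{equation}
In view of~\eqref{sym}, Proposition~\ref{prop:sol} applies to $B_c$, $\gamma_\beta$ and $s_j^\pm := s_c^\pm$. We call $Q_{j, \beta}$ the resulting soliton, and $\Phi_\beta$ its frame. Statement $(ii)$ is then clear.

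Assume first that $(x_n - c t_n)/\log t_n \to \pm \infty$. Since $|e^{i \theta}| = e^{- (x - c t) \Im k}$ at the zeros of $B_c$, all the $u$-derivatives of $e^{\pm i \theta(x_n + x, t_n)}$ tend to $0$ at these points. By~\eqref{jet}, any limit of $\Phi_{\beta_n}(x_n + \cdot, t_n)$ satisfies $\phi^\mp \equiv 0$, whatever the numbers $\beta_n$ are. Lemma~\ref{lem:rigid} and the compactness in Proposition~\ref{prop:trace} give
\begin{equation}
\label{outside}
Q_{j, \beta_n}(x_n + \cdot, t_n) \to s_j^\pm e_2 \quad {\rm in} \ H_{\rm loc}^1.
\end{equation}
If moreover $x_n/t_n \to c$, then the same argument applies to the frame in Proposition~\ref{prop:lim}, and $m(x_n + \cdot, t_n)$ has the same limit.

Given any times $t_n \to \infty$, we next extract a subsequence such that~\eqref{conv} holds at the points $c t_n$, and we take the corresponding number $\beta$. Let $x_n = c t_n + O(\log t_n)$. The matrices $M \Delta_\beta^{- 1}$ and $\Phi_\beta$ satisfy the same relation~\eqref{jet}, so that $M \Delta_\beta^{- 1} \adj \Phi_\beta \equiv 0$. This property passes to the limit along any convergent subsequence. By Proposition~\ref{prop:lim} and Lemma~\ref{lem:rigid}, the difference $(m - Q_{j, \beta})(x_n + \cdot, t_n)$ tends to $0$ in $H_{\rm loc}^1$. Together with the previous paragraph, this proves that
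$$\inf_{0 \leq \beta \leq 1} \ \sup_{|x - c t| \leq \sqrt{t}} \big\| (m - Q_{j, \beta})(\cdot, t) \big\|_{H^1(x, x + 1)} \to 0.$$
We choose $\beta_j(t)$ so as to achieve this infimum up to $1/t$. Using~\eqref{outside} again, we conclude that
\begin{equation}
\label{along}
\big( m - Q_{j, \beta_j(t_n)} \big)(x_n + \cdot, t_n) \to 0 \ {\rm in} \ H_{\rm loc}^1, \quad \text{whenever } x_n/t_n \to c_j.
\end{equation}

Assume now that $x_n/t_n \to c \in [- \infty, \infty]$, where $c$ is none of the $c_j$. Then $B_c$ has no zeros, so that $m(x_n + \cdot, t_n) \to s_c^- e_2$ by Proposition~\ref{prop:lim} and Lemma~\ref{lem:rigid}.

Each real eigenvalue gives a mass at least $2 \sqrt{\lambda_1}$ to $\gE$, so that they are finitely many. The sign $s_c^-$ only jumps at their speeds. For $N$ as in $(i)$, this gives
$$s_c^- = s^- + \sum_{j \leq N, \ c_j < c} (s_j^+ - s_j^-).$$
In view of~\eqref{outside} and~\eqref{along}, the function in~\eqref{resolution}, translated by $x_n$, therefore tends to $0$ in $H_{\rm loc}^1$ when $x_n/t_n \to c$, unless $c = c_j$ with $j > N$. In this last case, it is asymptotic to $Q_{j, \beta_j(t_n)} - s_j^- e_2$. Any map $q \in \boE$ satisfies $\| q - q(- \infty) \|_{H_{\rm ul}^1}^2 \leq C E(q)$, because $q_1^2 + q_3^2 \leq C E(q)$, so that $q_2$ keeps a constant sign when $E(q)$ is small. Estimate~\eqref{resolution} follows.

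The energy identity in $(iii)$ results from Proposition~\ref{prop:trace}, applied to $m$ and to each soliton. It shows that $E_j \to 0$. Finally, when $\gE(\{ v = c \}) = 0$, the frames in Proposition~\ref{prop:lim} have determinant $\pm 1$, hence unit columns. Therefore $|\psi^-(c t, t, u)| \to |a_{< c}(u)|$ as $t \to \infty$. We conclude by the uniform convergence in Proposition~\ref{prop:trace}, and by formula~\eqref{mass} below for $f = a_{< c}$.
\end{proof}

\subsection{Outline of the paper}

Section~\ref{sec:direct} contains the proofs of Propositions~\ref{prop:jost} and~\ref{prop:trace}, and of Theorem~\ref{thm:cauchy}. In Section~\ref{sec:sol}, we construct the solitons, and we prove Lemma~\ref{lem:rigid} and Corollary~\ref{cor:wall}. Proposition~\ref{prop:lim} is proved in Section~\ref{sec:lim}. Appendix~\ref{sec:hardy} collects the facts about bounded holomorphic functions that we use.

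\numberwithin{equation}{section}
\numberwithin{lem}{section}

\section{The spectral data and the Cauchy problem in the energy space}
\label{sec:direct}

Since $[\gs(b), \gs(b')] = \gs(b \times b')$, we can compute with vectors. Set $\hat{W} := \diag(w_2 w_3, w_3 w_1, w_1 w_2)$. The Lax pair of~\cite{Skl} is
\begin{equation}
\label{lax}
U := \gs(W m), \qquad V := \gs \big( \hat{W} m - W (m \times \partial_x m) \big).
\end{equation}
The identities $W b \times W b' = \hat{W}(b \times b')$, $W m \times \hat{W} m = W (W^2 m \times m)$ and $m \times (m \times \partial_x m) = - \partial_x m$ give
\begin{equation}
\label{zc}
\partial_t U - \partial_x V + [U, V] = \gs \Big( W \big( \partial_t m + \partial_x (m \times \partial_x m) - m \times J m \big) \Big),
\end{equation}
in the sense of distributions, as soon as $\partial_x m \in L_{\rm loc}^2$. For $b \in \C^3$, both $X = \gs(W b)$ and $X = \gs(\hat{W} b)$ satisfy
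\begin{equation}
\label{klein}
X(u + 2 K) = \tau_2 X(u) \tau_2, \qquad X(u + 2 i K') = \tau_3 X(u) \tau_3.
\end{equation}
When $b$ is real, they also satisfy $X(\bar{u}) = \overline{X(u)}$, and they are skew-Hermitian on $\partial \Sigma \setminus \boP$.

\subsection{Proof of Proposition~\ref{prop:jost}}

\begin{step}
The Jost solutions.
\end{step}

We construct $\psi^- = (f, g)^T$ when $s^- = 1$, the other cases being identical. Set $q_0 := i k (1 - m_2)/2$, and let $q_1$ and $q_2$ be the upper and lower off-diagonal entries of $U$. We solve
$$f(x) = 1 + \int_{- \infty}^x (q_0 f + q_1 g), \qquad g(x) = \int_{- \infty}^x e^{i k (x - y)} (q_2 f - q_0 g)(y) \, dy.$$
On $(- \infty, - R)$ with $R$ large, $q_0$ is small in $L^1 \cap L^\infty$, while $q_1$ and $q_2$ are small in $L^2$. Since $\Im k > 0$, the system is a contraction in $L^\infty \times L^2$, locally uniformly in $u \in \Sigma$ and $m \in \boE$. Its solution is holomorphic in $u$, continuous in $m$, and tends to $\epsilon_1$ at $- \infty$. Two solutions to $\varphi' = U \varphi$ have a constant Wronskian, so that they are proportional if they tend to $0$ along a common sequence. This gives uniqueness, and then~\eqref{sym}.

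The identity $2 (\Im w)^2 = |w^2| - \Re(w^2)$ and the relation $W^2 = k^2 + J$ show that $|\Im w_j| \leq \Im k$. Hence $U + U^* = \Im(W m) \cdot \tau$ has norm at most $\Im k$. As a consequence, $|\psi^-|$ is non-increasing in $x$, $|\psi^+|$ is non-decreasing, and both are bounded by $1$. This also gives the bound on $T$ at equal times.

\begin{step}
The transfer matrices.
\end{step}

Let $R(x, y, t)$ be the solution to $\partial_x R = U R$ with $R(y, y, t) = I$. Let $U_\varepsilon$ and $V_\varepsilon$ be space-time mollifications of $U$ and $V$, and define $R_\varepsilon$ from $U_\varepsilon$. By~\eqref{zc}, their curvature is $F_\varepsilon = [U_\varepsilon, V_\varepsilon] - [U, V]_\varepsilon$, which tends to $0$ in $L_{\rm loc}^1$. The matrix $Z_\varepsilon := \partial_t R_\varepsilon - V_\varepsilon(x) R_\varepsilon + R_\varepsilon V_\varepsilon(y)$ vanishes at $x = y$, and solves $\partial_x Z_\varepsilon = U_\varepsilon Z_\varepsilon + F_\varepsilon R_\varepsilon$. Hence, it tends to $0$ in $L_{\rm loc}^1(dt)$.

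Along a sequence of $\varepsilon$, we have $V_\varepsilon(x, \cdot) \to V(x, \cdot)$ in $L_{\rm loc}^1$ for all $x$ in a set $X$ of full measure, which does not depend on $u$. Therefore,
$$\partial_t R(x, y, t) = V(x, t) R(x, y, t) - R(x, y, t) V(y, t) \quad {\rm for} \ x, y \in X.$$
Fix $y \in X$, solve $A' = V(y, \cdot) A$ with $A(0) = I$, and set $\Psi(x, t) := R(x, y, t) A(t)$. Then $\partial_x \Psi = U \Psi$ for all $t$, and $\partial_t \Psi = V \Psi$ for all $x \in X$. The matrices $T(z', z) := \Psi(z') \Psi(z)^{- 1}$ are holomorphic, unimodular, and unitary on $\partial \Sigma \setminus \boP$.

\begin{step}
Proof of~\eqref{evol}.
\end{step}

Fix $t$. Since $e(m)$ is integrable on $\R \times [0, t]$, there exist points $y_n \to - \infty$ in $X$ such that $\int_0^t e(m)(y_n, s) \, ds \to 0$. Then $V(y_n, \cdot) \to - i \omega s^- \tau_2/2$ in $L^1(0, t)$. The solution $\varphi(x) := T((x, t), 0) \psi^-(0)$ to $\varphi' = U \varphi$ therefore satisfies
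$$e^{i k y_n/2} \varphi(y_n) = T \big( (y_n, t), (y_n, 0) \big) \psi^-(y_n, 0) \to e^{- i \omega t/2} \epsilon_{s^-}.$$
The Wronskian argument of Step 1 yields $\varphi = e^{- i \theta/2} \psi^-(\cdot, t)$. The second column is handled in the same way, and~\eqref{evol} follows. \qed

\subsection{Proof of Proposition~\ref{prop:trace}}

At $u = u_\kappa$, we have $U = h \cdot \tau/2$, with the real vector $h := (\kappa^2 - J)^{1/2} m$. Let $\psi$ be any non-zero solution to $\psi' = (U - \kappa/2) \psi$. Set $p := \langle \psi, \tau \psi \rangle/|\psi|^2 \in \S^2$ and $g := h \cdot p$. A direct computation gives
\begin{equation}
\label{bloch}
p' = h - g p, \qquad \big( \log |\psi|^2 \big)' = g - \kappa, \qquad \kappa^2 - g^2 = |p'|^2 + J m \cdot m,
\end{equation}
as well as
\begin{equation}
\label{bloch2}
\tfrac{1}{2} \big( |p'|^2 \big)' = h' \cdot p' - g |p'|^2.
\end{equation}

We take $\psi = \psi^-$, for which $g \to \kappa$ and $p' \to 0$ at $- \infty$. In the sequel, $\kappa$ is large, and the constants only depend on $E(m)$ and $J$. On the maximal half-line on which $g \geq \kappa/2$, we deduce from~\eqref{bloch2} that
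$$|p'(x)| \leq \kappa \int_{- \infty}^x e^{- \kappa (x - y)/2} |m'(y)| \, dy \leq \kappa^{1/2} \| m' \|_{L^2}.$$
By~\eqref{bloch}, we have $g = \kappa + O(1)$ there, so that this half-line is $\R$. We infer that $\| p' \|_{L^2} \leq 2 \| m' \|_{L^2}$ and $p = m + O(\kappa^{- 1/2})$. We also obtain that $p' \to 0$ at $+ \infty$, hence $p \to s^+ e_2$. The vectors $\psi^-$ and $\psi^+$ are thus asymptotically orthogonal at $+ \infty$, and $|\psi^-| \to |a|$. Integrating~\eqref{bloch} gives
\begin{equation}
\label{half}
- 2 \kappa \log |\psi^-(x)| = \frac{1}{2} \int_{- \infty}^x \big( |p'|^2 + J m \cdot m \big) + O(\kappa^{- 1}).
\end{equation}
Integrating~\eqref{bloch2} over $\R$ gives $\| p' \|_{L^2}^2 = \langle m', p' \rangle_{L^2} + O(\kappa^{- 1})$. Since $p'$ converges weakly to $m'$ as $\kappa \to \infty$, this convergence is strong. Moreover,
\begin{equation}
\label{defect}
E(m) = - 2 \kappa \log |a(u_\kappa)| + \frac{1}{2} \| m' - p' \|_{L^2}^2 + O(\kappa^{- 1}).
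\end{equation}
This proves the formula for $E(m)$. The other claims in $(i)$ follow from~\eqref{mass}.

All the maps in $\boI$ thus have the same energy, and~\eqref{defect} shows that $\| m' - p' \|_{L^2} \to 0$ uniformly on $\boI$. The uniform convergence in $(ii)$ follows from~\eqref{half}. For fixed $\kappa$, the function $p'' = h' - (h' \cdot p + |p'|^2) p - g p'$ is bounded in $L^2$, uniformly on $\boI$. Compactness then results from the Rellich theorem. \qed

\subsection{Proof of Theorem~\ref{thm:cauchy}}

For any $m^0 \in \boE$, there exists a weak solution on $\R \times \R_+$ with this datum (see~\cite{SSB} and~\cite[Theorem 2.1]{dL}). Negative times follow from the symmetry $m(x, t) \mapsto - m(x, - t)$. Propositions~\ref{prop:jost} and~\ref{prop:trace} show that any weak solution has constant energy.

Uniqueness follows from an argument of Borg-Marchenko type. Let $m$ and $\tilde{m}$ be two weak solutions with the same datum. By~\eqref{evol}, we have
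$$G := M(z) \tilde{M}(z)^{- 1} = T(z, 0) \tilde{T}(z, 0)^{- 1}.$$
The first expression gives $\| a G \| \leq 2$ on $\Sigma$. The second one shows that $G$ is holomorphic on $\C \setminus \boP$, and unitary on $\partial \Sigma \setminus \boP$. Lemma~\ref{lem:div} with $O = \R$, applied to the entries of $a G/2$, shows that $G$ is bounded on $\Sigma$. By~\eqref{sym} and Lemma~\ref{lem:liouville}, we get $G = \pm I$, with a constant sign by continuity. In view of~\eqref{ode}, this means that $m = \tilde{m}$.

Finally, let $m_n^0 \to m^0$ in $\boE$ and $t_n \to t$. The corresponding solutions $m_n$ are equicontinuous, with bounded energies. Their limits are weak solutions, so that $m_n \to m$ locally uniformly by uniqueness. The triples $(\partial_x m_n, m_{n, 1}, m_{n, 3})(\cdot, t_n)$ converge weakly in $L^2$, and strongly since the energies converge. The first and third components then converge uniformly on $\R$, and so does the second one. This proves the continuity with respect to both the time and the datum. \qed

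\section{The construction of the solitons}
\label{sec:sol}

\subsection{Proof of Lemma~\ref{lem:rigid}}

The matrix $G := \Phi \tilde{\Phi}^{- 1} = \Phi \adj \tilde{\Phi}/B$ is holomorphic. It is bounded because $B$ is a Blaschke product. Lemma~\ref{lem:liouville} gives $G = \pm I$, with a sign independent of $x$ by continuity. Hence $q = \tilde{q}$ by~\eqref{ode}. For a suitable choice of the signs $\pm$, the constants $s^+ e_2$ and $s^- e_2$ have the $B$-frames $(B \epsilon_{s^+}, \pm \epsilon_{- s^+})$ and $(\pm \epsilon_{s^-}, B \epsilon_{- s^-})$, respectively. The second claim follows by comparing $\Phi$ with them. \qed

\subsection{Proof of Proposition~\ref{prop:sol}}

We use a version of the dressing method~\cite{Bob} based on invariant subspaces, as in~\cite{SW}. It covers multiple zeros and infinitely many zeros at once.

\setcounter{step}{0}
\begin{step}
Construction of $\Phi(z)$ for fixed $z$.
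\end{step}

Let $H^2$ be the Hardy space of the disc, transported to $\Sigma$ by a conformal map. The rows
$$\boM(z) := \big\{ (f^-, f^+) \in (H^2)^2 : f^+ \equiv \gamma e^{- i \theta(z)} f^- \big\}$$
form a closed subspace, which is stable under multiplication by $H^\infty$ and contains $B (H^2)^2$. By the Beurling-Lax-Halmos theorem (see~\cite{Hel}), we have $\boM(z) = (H^2)^2 \, \Phi$ for a bounded holomorphic $2 \times 2$ matrix $\Phi$ with unitary boundary values. This matrix is unique up to a constant unitary factor on the left.

Since $B I$ is a left multiple of $\Phi$, the function $\det \Phi$ divides $B^2$. Since both rows of $\Phi$ lie in $\boM(z)$, we have $\det \Phi \equiv 0$. Let $u_0$ be a zero of $B$, and let $B_0$ be the product $B$ with this zero entirely removed. The space $\boM(z)$ contains $(0, B)$ and $(B_0, B_0 f)$, where $f \in H^\infty$ has the jet of $\gamma e^{- i \theta}$ at $u_0$. Hence $\det \Phi$ divides $B B_0$, and neither column of $\Phi$ vanishes at $u_0$. We conclude that $\det \Phi = B$ up to a unimodular constant.

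Set $D := \diag(s^-, - s^+)$. The space $\boM(z)$ is invariant under $f \mapsto \overline{f(\bar{u})}$ and $f \mapsto f(u + 2 K) D$. The first invariance gives $\overline{\Phi(\bar{u})} = C \Phi(u)$, with $C$ unitary and $\bar{C} C = I$. Such a matrix is symmetric, so that $C = O^T O$ with $O$ unitary. Replacing $\Phi$ by $O \Phi$, we can assume that $C = I$. The second invariance then gives $\Phi(u + 2 K) D = A \Phi(u)$, with $A$ real and orthogonal, and $\det A = s^- s^+ \det D = - 1$. Thus $A$ is a reflection, and we can assume that $A = \tau_2$ after a rotation. Multiplying by $\tau_2$ if necessary, we obtain~\eqref{sym} and $\det \Phi = B$. These conditions determine $\Phi = \Phi(z)$ up to its sign.

A unitary matrix satisfies $\bar{X} = \tau_3 X \tau_3/\det X$. Hence, the boundary values of $\Phi$ satisfy $\Phi(u + 2 i K') = \tau_3 \Phi(u) \tau_3/B(u)$ on $\R - i K'$. The zeros of $B$ stay away from $\boP$. By the Morera theorem, this formula extends $\Phi$ holomorphically to a disc $\boD$ centred at $i K'$, on which $\Phi$ and $\Phi^{- 1}$ are bounded uniformly in $z$.

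\begin{step}
Lipschitz dependence on $z$.
\end{step}

Set
$$T(z', z) := \Phi(z') \, e^{- i (\theta(z') - \theta(z)) \tau_2/2} \, \Phi(z)^{- 1}.$$
The definition of $\boM$ gives $B T \equiv 0$. By Lemma~\ref{lem:max}, the matrix $T$ is locally bounded on $\overline{\Sigma} \setminus \boP$. Its boundary values lie in $SU(2)$, so that the reflection above extends it to a holomorphic function on $\C \setminus \boP$ satisfying~\eqref{klein}.

Let $\delta := |z' - z| \leq 1$, and $H := \Phi(z') \Phi(z)^{- 1}$. We have $T - H = O(\delta)$ on a fixed annulus around $i K'$ in $\boD$. Using a cut-off function, we glue $H$ inside this annulus to $T$ outside, and we do the same around the other points of $\boP$ according to~\eqref{klein}. We obtain a smooth doubly periodic matrix $\tilde{T}$, with $\bar{\partial} \tilde{T} = O(\delta)$. It therefore differs from its mean value by $O(\delta)$. By~\eqref{klein}, this mean value commutes with $\tau_2$ and $\tau_3$, so that it is scalar. Since $\det H = 1$, we get $\tilde{T} = \pm I + O(\delta)$.

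As $\R^2$ is simply connected, we can then choose the signs so that $\Phi$ near $i K'$, and $\Psi(z) := T(z, 0)$ on the compact subsets of $\C \setminus \boP$, are locally Lipschitz functions of $z$.

\begin{step}
The equation.
\end{step}

Near $i K'$, we define a vector $P(z, u) \in \C^3$ by $P \cdot \tau = \Phi \tau_2 \Phi^{- 1}$, and we expand it in the local coordinate $1/k$ as
$$P = Q + \frac{P_1}{k} + O(k^{- 2}).$$
This defines $Q(z)$, which only depends on $\boM(z)$. It is real since $\Phi(i K')$ is unitary, and the identity $P \cdot P = 1$ gives $|Q| = 1$ and $Q \cdot P_1 = 0$. For almost every $z$, the traceless matrices
$$U := \partial_x \Psi \, \Psi^{- 1} = \partial_x \Phi \, \Phi^{- 1} + \gs(k P), \qquad V := \partial_t \Psi \, \Psi^{- 1} = \partial_t \Phi \, \Phi^{- 1} + \gs(\omega P)$$
are holomorphic on $\C \setminus \boP$ and satisfy~\eqref{klein}. Near $i K'$, we have $W = k + O(1/k)$, $\hat{W} = k^2 + O(1)$ and $\omega = k^2 + O(1)$. Hence $U - \gs(W Q)$ and $V - \gs(\hat{W} Q + W P_1)$ have no poles. They are constant by the Liouville theorem, scalar by~\eqref{klein}, and thus zero.

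The definition of $P$ then gives $\partial_x P = W Q \times P$. Letting $k \to \infty$, we find $\partial_x Q = Q \times P_1$, that is $P_1 = - Q \times \partial_x Q$. So $(U, V)$ is the pair~\eqref{lax} for $Q$. Its curvature vanishes since it derives from $\Psi$, and $Q$ solves~\eqref{LL} by~\eqref{zc}. The identity $\Phi(z) e^{- i \theta \tau_2/2} = \Psi(z) \Phi(0)$ shows that $\Phi(\cdot, t)$ is a $B$-frame of $Q(\cdot, t)$.

\begin{step}
The energy and the spectral data of $Q$.
\end{step}

We apply~\eqref{bloch} to $\psi = \phi^-$. Since $2 \kappa (\kappa - g) \geq \kappa^2 - g^2$ and $|B| \leq |\phi^-| \leq 1$, we get
$$\frac{1}{2} \int_\R \big( |p'|^2 + J Q \cdot Q \big) \leq - 2 \kappa \log |B(u_\kappa)|.$$
The right-hand side is bounded, because $B$ is holomorphic and unimodular at $i K'$. As $\kappa \to \infty$, we have $p \to Q$ pointwise. By lower semicontinuity, the energy of $Q$ is bounded.

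Let $\psi_Q^\pm$ and $a_Q$ be the Jost solutions of $Q(\cdot, 0)$ and their determinant. The Wronskian argument gives $\phi^\pm = f^\pm(u) \psi_Q^\pm$, with $|f^\pm| \leq 1$ and $f^- f^+ a_Q = B$. Hence, the functions $f^\pm$ are Blaschke products dividing $B$. They have no zeros by Step 1, and they are real on $\R$, so that they equal $1$ or $- 1$. Therefore $a_Q = \pm B$, and~\eqref{sym} identifies the limits of $Q$. \qed

\subsection{Proof of Corollary~\ref{cor:wall}}

For $u_* \in \R$, Proposition~\ref{prop:sol} provides a travelling wave, for which $a$ is the Blaschke product with simple zeros $u_* + 2 K \Z$. Its speed is $v(u_*)$ and its energy is $2 \Im k(u_*)$. As $u_*$ varies, these values cover all the solutions to~\eqref{walls}. Translations and half-turns do not change $|a|$, so that $m_*$ has such spectral data.

The function $a$ depends continuously on $m^0$. By the Hurwitz theorem and symmetry, a datum close to $m_*$ has a simple real eigenvalue close to $u_*$. By Proposition~\ref{prop:trace}, the remaining mass of $\gE$ is small. This excludes other real eigenvalues. The convergence is then~\eqref{along}. Indeed, if $S_c$ is constant, then $Q_{j, \beta}$ is a fixed travelling wave. Otherwise, by~\eqref{shift}, the maps $Q_{j, \beta}$ are bounded translates of a fixed travelling wave, and the convergence in Corollary~\ref{cor:wall} is to be understood up to these bounded translations. \qed

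\section{The long-time limits}
\label{sec:lim}

This section is devoted to the proof of Proposition~\ref{prop:lim}. The matrix $M_\infty = (\psi_\infty^-, \psi_\infty^+)$ satisfies~\eqref{ode} with $m = m_\infty$, the symmetries~\eqref{sym}, and $\det M_\infty = a$. We only have to prove that
\begin{equation}
\label{goal}
|\psi_\infty^-| \leq |a_{< c} \, S_c^\beta| \quad {\rm and} \quad |\psi_\infty^+| \leq |a_{> c} \, S_c^{1 - \beta}|.
\end{equation}
We argue at $x = 0$, and we set $z_n := (x_n, t_n)$. The other values of $x$ follow by considering the sequences $x_n + x$, for which Step 2 provides the same number $\beta$.

\setcounter{step}{0}
\begin{step}
We have $|\psi_\infty^-| \leq |a_{< c}|$ and $|\psi_\infty^+| \leq |a_{> c}|$.
\end{step}

Let $\boD \subset \{ v < c \}$ be a closed disc or half-disc as in Lemma~\ref{lem:max}. Fix a point $z_* = (x_*, 0)$, and set $\theta_n := \theta(z_n) - \theta(z_*)$. Then $\Im \theta_n = (x_n - x_* - v t_n) \Im k$ is non-negative on $\boD$ for $n$ large, and it tends to $+ \infty$ on $\boD \cap \Sigma$. By~\eqref{evol},
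$$H_n := e^{i \theta_n/2} \, T(z_n, z_*) = \frac{1}{a} \, M(z_n) \diag \big( 1, e^{i \theta_n} \big) \adj M(z_*).$$
The first expression is holomorphic near $\boD$, and unitary on $\partial \Sigma$. The second one gives $\| a H_n \| \leq 2$ on $\boD \cap \Sigma$. Lemma~\ref{lem:max} yields $\| H_n \| \leq e^{h_\boD}$, where $h_\boD$ depends neither on $n$ nor on $x_*$. In the limit $n \to \infty$, we obtain
$$|\psi_\infty^-| \, |\psi^+(z_*)| \leq |a| \, e^{h_\boD}.$$
We let $x_* \to + \infty$, so that $|\psi^+(z_*)| \to 1$. Since $h_\boD$ vanishes on $\partial \Sigma$, Lemma~\ref{lem:div} applies to the component of $\psi_\infty^-$ along any unit vector. This gives the first inequality. The second one follows in the same way on $\{ v > c \}$, by using $e^{- i \theta_n/2} \, T(z_n, z_*)$ and letting $x_* \to - \infty$.

This completes the proof when $S_c$ is constant, in particular when $c = \pm \infty$.

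\begin{step}
The atoms with speed $c$ are entirely shared between the two columns.
\end{step}

Let $u_0$ be a boundary point with speed $c$. Near $u_0$, we use the coordinate $k$, and we set $k_0 := k(u_0)$. For a non-zero bounded holomorphic function $f$, scalar or vector-valued, we define
$$\alpha(f) := \liminf_{\varepsilon \to 0^+} \big( - \varepsilon \log |f(k_0 + i \varepsilon)| \big).$$
For a scalar function, $\pi \alpha(f)$ is the mass of its boundary measure at $u_0$, so that $\alpha$ is additive on products. For a vector, it is the least value of $\alpha$ among the components. It does not change under multiplication by a matrix which is holomorphic and invertible near $u_0$. Hence $\alpha(\psi^\pm(x, 0))$ does not depend on $x$, and it is zero because $|\psi^\pm(x, 0)| \to 1$ as $x \to \pm \infty$.

Let $z_n' := (x_n', t_n)$, with $x_n' - x_n = O(\log t_n)$, and assume that $\psi^+(z_n')$ converges to $\tilde{\psi}_\infty^+$. We claim that
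\begin{equation}
\label{atoms}
\alpha(\psi_\infty^-) + \alpha(\tilde{\psi}_\infty^+) \geq \alpha(a).
\end{equation}
The proof relies on a Wronskian in the spectral variable, as does the second main theorem of Nevanlinna. Choose a unit vector $\eta$ such that the components of $(\eta^-, \eta^+)^T := \adj M(0) \, \eta$ are non-zero and satisfy $\alpha(\eta^\pm) = 0$. By the previous paragraph, this excludes at most two directions. Set $F^\pm := \eta^\pm \psi^\pm(z_n)$ and $X^\pm := e^{\pm i \theta(z_n)/2} F^\pm$. By~\eqref{evol},
$$X := X^- + X^+ = a \, T(z_n, 0) \, \eta.$$
Writing $\partial$ for $d/dk$, we have the identity
\begin{align}
\label{Y1}
Y_n & := i \, \partial \theta(z_n) \, F^- (F^+)^T + F^- (\partial F^+)^T - F^+ (\partial F^-)^T\\
\label{Y2}
& = X^- (\partial X)^T - X (\partial X^-)^T + \frac{i}{2} \, \partial \theta(z_n) \big( F^- (F^+)^T - F^+ (F^-)^T \big).
\end{align}
The entries of the last bracket are $0$ and $\pm \eta^- \eta^+ a$.

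Let $\boD$ be a small disc in $\{ \Im k > 0 \}$, tangent to $\R$ at $k_0$. On $\boD$, we have $|k - k_0|^2 \leq C \Im k$. By the Cauchy estimates, $(k - k_0)^2 \partial f$ is then bounded on $\boD$ whenever $f$ is bounded and holomorphic in $\Sigma$ near $u_0$. The function $S := e^{- i \alpha(a)/(k - k_0)}$ has a constant modulus on $\partial \boD \setminus \{ k_0 \}$, and $a/S$ is bounded near $u_0$. Finally, the matrix $R_n := e^{- i k (x_n' - x_n)/2} \, T(z_n', z_n)$ maps $\psi^+(z_n)$ to $\psi^+(z_n')$. By Proposition~\ref{prop:jost}, we have $\| R_n \| \leq t_n^{1/2}$ on $\boD$, provided that $\boD$ is small enough. We consider
$$Z_n := \frac{(k - k_0)^2}{t_n} \, Y_n R_n^T.$$
By~\eqref{Y1}, we have, uniformly on $\boD$,
$$Z_n = i (k - k_0)^2 \Big( \frac{x_n}{t_n} + \partial \omega \Big) \, \eta^- \eta^+ \, \psi^-(z_n) \, \psi^+(z_n')^T + O \big( t_n^{- 1/2} \big).$$
In particular, $Z_n$ is bounded independently of $n$. By~\eqref{Y2}, the quotient $Z_n/S$ is bounded on $\boD$ for each fixed $n$. The maximum principle then gives $\| Z_n \| \leq C |S|$ on $\boD$, with $C$ independent of $n$. In the limit, we get
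$$|k - k_0|^2 \, |c + \partial \omega| \, |\eta^- \eta^+| \, |\psi_\infty^-| \, |\tilde{\psi}_\infty^+| \leq C |S| \quad {\rm on} \ \boD.$$
Since $c + \partial \omega$ vanishes to a finite order at $k_0$, this proves~\eqref{atoms}.

We first take $x_n' = x_n$. The reverse inequality holds since $\det M_\infty = a$, so that
$$\alpha(\psi_\infty^-) = \beta \, \alpha(a) \quad {\rm and} \quad \alpha(\psi_\infty^+) = (1 - \beta) \, \alpha(a),$$
for a number $\beta \in [0, 1]$. By~\eqref{sym}, the same is true at all the boundary points with speed $c$. Together with Step 1 and~\eqref{order}, applied to the components along any unit vector, this proves~\eqref{goal}. For a second sequence, with number $\beta'$, inequality~\eqref{atoms} reads $\beta \geq \beta'$ when $\alpha(a) > 0$. Exchanging the two sequences gives $\beta = \beta'$, which ends the proof of Proposition~\ref{prop:lim}. \qed

\appendix
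\section{Bounded holomorphic functions on the strip}
\label{sec:hardy}

We recall the canonical factorization (see e.g.~\cite[Chapter II]{Gar}), transported to $\Sigma$. Let $f$ be holomorphic and non-zero, with $|f| \leq 1$. Then $- \log |f|$ is, in a unique way, the sum of the Green potential of the zeros of $f$, and of the Poisson integral of a non-negative boundary measure $\nu_f$. On $\partial \Sigma \setminus \boP$, this measure is the weak limit of $- \log |f| \, dk$ on $\{ \Im k = \varepsilon \}$. It vanishes exactly for the Blaschke products. For two such functions,
\begin{equation}
\label{order}
|f| \leq |g| \quad \Longleftrightarrow \quad f/g \ \text{is holomorphic and} \ \nu_f \geq \nu_g.
\end{equation}

Assume that $f$ is symmetric. Since $|f|$ is periodic, $\nu_f$ does not charge the two ends of the strip. The product $f(u) f(- u)$ is a bounded holomorphic function of $k$ in the upper half-plane, which equals $|f(u_\kappa)|^2$ at $k = i \kappa$. Its canonical factorization reads
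$$- 2 \kappa \log |f(u_\kappa)| = L \kappa^2 + \sum_{f(u) = 0} \kappa \log \Big| \frac{i \kappa - \overline{k(u)}}{i \kappa - k(u)} \Big| + \frac{1}{\pi} \int \frac{\kappa^2}{\kappa^2 + k^2} \, d\nu_f.$$
Here, the sum and the integral are taken modulo $2 K$, and $L \geq 0$ is proportional to the mass of $\nu_f$ on $\boP$. Assume that the left-hand side is bounded as $\kappa \to \infty$, which is the case when $|f| \geq |a|$. Then $L = 0$, and the Fatou lemma and the dominated convergence theorem give
\begin{equation}
\label{mass}
\lim_{\kappa \to \infty} - 2 \kappa \log |f(u_\kappa)| = \sum_{f(u) = 0} 2 \Im k(u) + \frac{1}{\pi} \nu_f \big( \partial \Sigma/2 K \Z \big).
\end{equation}

\begin{lem}
\label{lem:div}
Let $O \subset \R$ be open, and let $a_O$ be the factor of $a$ corresponding to $\{ v \in O \}$. Let $f$ be holomorphic on $\Sigma$, with $|f| \leq 1$. Assume that $f/a$ is locally bounded on $\{ v \in O \}$, and that $\limsup |f/a| \leq 1$ at each point of $\partial \Sigma$ in this set. Then $|f| \leq |a_O|$.
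\end{lem}

\begin{proof}
We can assume that $f$ is non-zero. The description of the boundary measures as weak limits gives $\nu_f \geq \nu$ on the relatively open set $\{ v \in O \}$. The conclusion follows from~\eqref{order}. Note that $|a_\R| = |a|$, since $\nu$ charges neither $\boP$ nor the ends of the strip.
\end{proof}

\begin{lem}
\label{lem:max}
Let $f$ be holomorphic and non-zero on $\Sigma$, with $|f| \leq 1$. Let $\boD \subset \overline{\Sigma} \setminus \boP$ be either a closed disc in $\Sigma$, or a small closed half-disc with its diameter on $\partial \Sigma$. There exists a function $h_\boD$, harmonic in the interior of $\boD$ and tending to $0$ on the open diameter, with the following property. If a matrix $H$ is holomorphic and bounded in the interior of $\boD$, with $\| f H \| \leq 2$, and if $\| H \| \leq 1$ almost everywhere on $\boD \cap \partial \Sigma$, then $\| H \| \leq e^{h_\boD}$.

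Moreover, if $f$ is a Blaschke product, $H$ is holomorphic and $f H$ is bounded on $\boD$, then $H$ is bounded near each point of the open diameter.
\end{lem}

\begin{proof}
Since $\log |f|$ is subharmonic, non-positive and not identically $- \infty$, it is integrable with respect to the harmonic measure of $\boD$. We define $h_\boD$ as the harmonic extension of the function equal to $\log(2/|f|)$ on $\partial \boD \cap \Sigma$, and to $0$ on $\partial \Sigma$. The first claim follows from the subharmonicity of $\log \| H \|$.

For the second one, we can assume that $\| f H \| \leq 1$. We apply the first claim to $f H/f_N$, where $f_N$ are the finite partial products of $f$, and we let $N \to \infty$.
\end{proof}

\begin{lem}
\label{lem:liouville}
Let $G : \Sigma \to SL_2(\C)$ be bounded and holomorphic, with unitary boundary values. If $G(\bar{u}) = \overline{G(u)}$ and $G(u + 2 K) = \tau_2 G(u) \tau_2$, then $G = \pm I$.
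\end{lem}

\begin{proof}
The maximum principle gives $\| G \| \leq 1$. Since $\det G = 1$, the matrix $G$ is unitary on $\Sigma$, hence constant. The symmetries make it real and diagonal.
\end{proof}

\end{document}
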